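\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[text={6.5truein,9truein},left=1truein,top=1truein]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\newtheorem{fact}[para]{Fact}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}

\newcommand\HH{\mathbb{H}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cals{\mathcal{S}}
\newcommand\calv{\mathcal{V}}
\newcommand\Hull{\mathrm{Hull}}
\newcommand\vol{\mathrm{vol}}

\begin{document}

\title[Comparing hyperbolic manifolds in exponential time]{The homeomorphism problem for hyperbolic manifolds in exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

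\begin{abstract}
A canonical Delaunay tessellation of a finite-volume hyperbolic manifold of fixed dimension $n\geq3$ is computed, from an arbitrary topological triangulation with $t$ simplices, in time $2^{O(t)}$. The homeomorphism problem for these manifolds and the equivalence problem for hyperbolic knots are thereby solved in singly exponential time. The same bound is proved for computing the Epstein--Penner decomposition.
\end{abstract}

\maketitle

This paper uses a convex hull construction to decide, in singly exponential time, whether two triangulated hyperbolic manifolds are homeomorphic. The problem has long been known to be decidable: see Manning \cite{Man} for closed $3$-manifolds, and Sela \cite{Sela} and Dahmani--Groves \cite{DG} in general. Quantitative results came later. Kuperberg bounded the running time for closed oriented $3$-manifolds by a tower of exponentials of fixed height \cite{Kup}. Scull obtained the bound $2^{2^{t^{O(t)}}}$ for closed hyperbolic $3$-manifolds with $t$ tetrahedra \cite{Scull}, and this is the best earlier bound that we know of.

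We lower it to $2^{O(t)}$, allow cusps and any dimension $n\geq 3$, and compute a complete invariant.

\newcommand\Main{Fix $n\geq 3$. There is a deterministic algorithm with the following properties. Its input is a triangulation, with $t$ simplices of top dimension, of a compact, connected, orientable $n$-manifold whose interior $M$ admits a complete hyperbolic metric of finite volume. In time $2^{O(t)}$ it outputs a string $s(M)$ such that:\begin{enumerate}
\item $s(M)$ encodes a triangulation of the end compactification of $M$; and
\item two inputs give the same string if and only if their interiors are homeomorphic.\end{enumerate}
In particular, the homeomorphism problem for such manifolds is solvable in time $2^{O(t)}$.}
\newtheorem*{MainTheorem}{Theorem \ref{main}}
\begin{MainTheorem}\Main\end{MainTheorem}

The input is purely combinatorial. It is promised to be hyperbolic, but no metric is supplied, and its simplices need not be isotopic to geodesic ones. Time is counted in bit operations, and all implied constants depend only on $n$.

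\newcommand\Knots{Given diagrams of two hyperbolic knots, each with at most $c$ crossings, one can decide in time $2^{O(c)}$ whether a homeomorphism of $S^3$ takes one knot to the other.}
\newtheorem*{KnotCorollary}{Corollary \ref{knots}}
\begin{KnotCorollary}\Knots\end{KnotCorollary}

This matches the bound of Hass--Lagarias--Pippenger for recognizing the unknot \cite{HLP}. For comparison, the bound of Coward--Lackenby on Reidemeister moves between arbitrary diagrams is a tower of exponential height \cite{CL}. Lackenby has given a polynomial bound for each fixed link type, with a polynomial that depends on the type \cite{Lac}.

Comparing manifolds through convex hulls in $\RR^{n+1}$ is the method of Weeks \cite{Weeks} and Hodgson--Weeks \cite{HW}, who use the decomposition of Epstein--Penner \cite{EP}. Their procedures work very well in practice but are not guaranteed to succeed. We use the version of the construction due to DeBlois \cite{DeB}, which takes the convex hull of the preimage of a \emph{finite} subset of $M$. It treats closed and cusped manifolds together, since each cusp is enclosed by a face with a light-like support plane. Applied to a canonically chosen finite set, it produces $s(M)$. Our estimates also compute the Epstein--Penner decomposition in time $2^{O(t)}$; see Proposition \ref{EP}.

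The difficulty is to find the points whose hull is to be taken. As in \cite{Man}, \cite{Kup} and \cite{Scull}, we begin by solving polynomial equations. This gives a list of representations, an unknown one of which is discrete and faithful. Our only bound on how far its generators move a base point is $2^{O(t)}$, and a ball of this radius holds doubly exponentially many orbit points. The hull, on the other hand, is determined by the elements that move a base point a distance $O(t)$.

Proposition \ref{short} is the main new step. It finds all such elements in a subgroup of index $O(t)$, using the fact that the straightened triangulation has degree $\pm1$ and volume $O(t)$. In Section \ref{voronoi} we use this subgroup to identify the faithful representation and then recover the whole group. Sections \ref{tools} and \ref{reps} are preparatory. Section \ref{thin} bounds the depth of the thin part, following ideas of Reznikov \cite{Rez} and White \cite{White}. The convex hull is taken in Section \ref{hull}.

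\section{A short list of tools}\label{tools}

We write $\circ$ for the Lorentzian inner product on $\RR^{n+1}$, use the hyperboloid model of $\HH^n$, and put $G=\mathit{SO}^+(1,n)$. The open ball of radius $r$ about $x$ is $B(x,r)$. A \emph{translation} is a parabolic isometry that acts as a Euclidean translation on its invariant horospheres. When a base point $x$ is understood, we put
$$|g|=d(x,gx),\qquad \Gamma[r]=\{g\in\Gamma\,:\,|g|\leq r\}.$$

The first fact combines Theorem 6.23 of \cite{DeB} with 6.6, 6.19--6.21 and 6.26 there.

\begin{fact}\label{deblois} Let $\Gamma<G$ be a torsion-free lattice, and let $\cals\subset\HH^n$ be a non-empty union of finitely many orbits. The faces of the closed convex hull $\Hull(\cals)\subset\RR^{n+1}$ form a locally finite family. They project radially to a $\Gamma$-invariant polyhedral decomposition of $\HH^n$ with vertex set $\cals$, the \emph{Delaunay tessellation}. Each parabolic fixed point has one \emph{horospherical} $n$-cell, which lies between two horoballs centered at that point. Every other cell is compact, and its vertices lie on the boundary of a metric ball whose interior misses $\cals$.\end{fact}

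For a finite set $\Sigma\subset G$, let $V(\Sigma)=\{y\,:\,d(y,x)\leq d(y,gx)\mbox{ for all }g\in\Sigma\}$. Say that $\Sigma$ \emph{passes the Poincar\'e test} if no non-trivial member of it fixes $x$, and:
\begin{itemize}
\item the cone in $\RR^{n+1}$ given by the inequalities $y\circ x\geq y\circ gx$ is spanned by future-pointing time-like or light-like vectors, so that $V(\Sigma)$ has finite volume;
\item each side of $V(\Sigma)$ is determined by a unique $g\in\Sigma$, and is the image under $g$ of a side determined by $g^{-1}$; and
\item around each cycle of codimension-two faces, the dihedral angles sum to $2\pi$ and the product of the side pairings is the identity.\end{itemize}

\begin{fact}\label{poincare} If $\Sigma$ passes the test, then the side pairings generate a lattice $\Lambda$, and $V(\Sigma)$ is the Voronoi cell of $x$ in $\Lambda x$. The pairing and cycle relations present $\Lambda$.\end{fact}

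This is Poincar\'e's polyhedron theorem \cite{EPe}. Its completeness hypothesis holds because $d(x,\cdot)$ descends to a proper function on the glued-up space. Conversely, a finite subset of a torsion-free lattice passes if it contains the side pairings of the Voronoi cell. The use of this test in computation goes back to Riley \cite{Riley}.

Note that for $\gamma\in\Lambda-\{1\}$, some side pairing $g$ has $|g^{-1}\gamma|<|\gamma|$. Hence $\Lambda[r]$ can be listed by a breadth-first search that never leaves $\Lambda[r]$.

\begin{fact}\label{rigidity} Let $n\geq3$, and let $\Gamma<G$ be a torsion-free lattice.\begin{enumerate}
\item The image of a discrete, faithful representation $\Gamma\to G$ is a lattice \cite{Pra2}, and the representation is conjugation by an isometry \cite{Mos}, \cite{Pra1}.
\item A representation $\Gamma\to G$ near enough to the inclusion is conjugate to it, provided when $n=3$ that it takes parabolics to parabolics \cite{Weil}, \cite{Gar}, \cite{GR}.\end{enumerate}\end{fact}

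\begin{fact}[\cite{BPR}, Chapters 12 and 13]\label{sampling} Consider $O(t)$ polynomial equations in $O(t)$ real variables, of bounded degree and with bounded integer coefficients. In time $2^{O(t)}$ one can compute a finite set of solutions that meets every component of the solution set. The coordinates of each solution are given as elements of a real number field $K=\mathbb{Q}(\theta)$.\end{fact}

All our computations are exact, and each takes place in one such field. The \emph{size} of an element of $K$ is the number of bits used to write it as a rational polynomial in $\theta$ and to specify $\theta$. Field operations and comparisons take time polynomial in the sizes \cite{BPR}. A product of $2^{O(t)}$ matrices of size $2^{O(t)}$ again has size $2^{O(t)}$.

By quantifier elimination, any fixed first-order condition on a bounded number of elements of $K$ can be tested in polynomial time. One example is the condition that a geodesic simplex meets a ball. For this purpose we represent points by time-like vectors without normalizing them, and we take each radius used by the algorithm to have a rational hyperbolic cosine.

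Since $n$ is fixed, the faces of a polyhedral cone can be found by brute force in polynomial time. The Poincar\'e test therefore also takes polynomial time. (Once the product around a cycle is known to be trivial, its angle sum lies in $2\pi\ZZ$, and it suffices to approximate it.)

\section{Representations and straight simplices}\label{reps}

Let $X$ be the input triangulation, subdivided so that it is simplicial, and let $\Pi=\pi_1X$. A spanning tree determines $O(t)$ generators of $\Pi$. Let $Y$ be obtained from the universal cover $\widetilde X$ by coning off each boundary component. After changing $t$ by a bounded factor, we may assume that $Y$ has $t$ orbits of $n$-simplices. Choose representatives $\sigma_1,\hdots,\sigma_t$ that meet a fixed lift of the tree.

Introduce an unknown $g_e\in G$ for each oriented edge $e$ of $X$. For each vertex $v$ of $\partial X$, introduce an unknown light-like vector $u_v$ with initial entry at least $1$. Impose the equations
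$$g_{vw}g_{wv}=1,\qquad g_{vw}g_{ww'}=g_{vw'}\ \mbox{ for triangles }vww',\qquad g_{vw}u_w=u_v\ \mbox{ for edges }vw\subset\partial X.$$
An inequality $a\geq1$ can be written $a=1+b^2$, so Fact \ref{sampling} applies. We call the solutions that it produces \emph{candidates}. Every solution determines a representation $\rho\colon\Pi\to G$. Call the solution \emph{geometric} if $\rho$ is discrete and faithful.

\begin{lemma}\label{candidate} Some candidate is geometric. Consequently, one can decide in time $2^{O(t)}$ whether a word of length $2^{O(t)}$ is trivial in $\Pi$.\end{lemma}

\begin{proof} Geometric solutions exist, since a parabolic group fixes a light-like vector. We show that they form an open and closed subset of the solution set. By Fact \ref{rigidity}(1) their representations are all conjugate. The conjugacy class is closed, because the conjugators in a convergent sequence of conjugates of a non-elementary representation stay bounded.

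Openness follows from Fact \ref{rigidity}(2) once its proviso is checked. Let $n=3$, and consider a solution near a geometric one. Two generators of a peripheral group fix a light-like vector, so they act on a horosphere by $\zeta\mapsto a\zeta+b$ and $\zeta\mapsto a'\zeta+b'$. Here $a$ and $a'$ are unit complex numbers near $1$, and $b'/b$ is near a fixed non-real number. The generators commute, so $(a-1)b'=(a'-1)b$. Each of $a-1$ and $a'-1$ is zero or has argument near $\pm\pi/2$, and it follows that $a=a'=1$.

Finally, a word is trivial in $\Pi$ if and only if every candidate takes it to the identity.\end{proof}

A solution places each vertex of $Y$ in $\RR^{n+1}$. If $\tilde v$ is a lift of $v$, and $g$ is the product of the $g_e$ along an edge path from the base vertex to $\tilde v$, we place $\tilde v$ at $g(1,0,\hdots,0)$. A cone point adjacent to $\tilde v$ is placed at $gu_v$. Extending linearly and projecting radially gives an equivariant \emph{straight map} $f$ from $Y$, less its cone points, to $\HH^n$. We say that a simplex of $Y$ meets a set if its image does.

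\emph{Until the end of Section \ref{finding}, fix a geometric candidate, put $\Gamma=\rho(\Pi)$, and identify $M$ with $\HH^n/\Gamma$.}

The map $f$ descends to a homotopy equivalence. Points approaching a cone point go arbitrarily deep into the corresponding cusp, so this map is proper, and it is a homotopy equivalence on each end. It therefore has degree $\pm1$. Geodesic simplices have bounded volume, so $\vol(M)=O(t)$.

Fix $\epsilon>0$ with $3\epsilon$ less than the Margulis constant. A point of $\HH^n$ is \emph{thick} if every non-trivial element of $\Gamma$ moves it at least $\epsilon$. Let $\Theta$ be the set of thick points. Also fix $\delta$ so that every geodesic $n$-simplex lies within $\delta-1$ of the union of its edges.

\begin{lemma}\label{samples} One can compute $2^{O(t)}$ \emph{sample points} on the edges of each $f(\sigma_i)$ so that every thick point of $f(\sigma_i)$ is within $\delta$ of one of them. For $z\in\Theta$, at most $2^{O(t+r)}$ of the $n$-simplices of $Y$ meet $B(z,r)$.\end{lemma}

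\begin{proof} The vertices of $f(\sigma_i)$ have size $2^{O(t)}$, so its compact edges have length $2^{O(t)}$. Suppose an edge is a ray. Its ideal endpoint is fixed by a non-trivial element of word length $O(t)$. By Bieberbach's theorems, a bounded power $\tau$ of this element is a translation, and it moves the initial point of the ray a distance $2^{O(t)}$. Now $\sinh\frac12 d(y,\tau y)$ is inversely proportional to the height of $y$ in the upper half-space model. So only an initial segment of the ray, of length $r+2^{O(t)}$, comes within $r$ of $\Theta$.

For an edge with vertices $v$ and $w$, take the points represented by $v+2^jw$ for $|j|\leq L$. Consecutive ones are less than $1$ apart. For a suitable $L=2^{O(t)}$ they are $1$-dense in the part of the edge within $\delta$ of $\Theta$. This proves the first assertion.

If $\gamma\sigma_i$ meets $B(z,r)$, then $\gamma^{-1}z$ lies within $r+\delta$ of one of boundedly many segments of length $r+2^{O(t)}$. The orbit $\Gamma z$ is $\epsilon$-separated, so comparing volumes gives the second assertion.\end{proof}

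\begin{definition} Let $B$ be an open ball. Among the $n$-simplices of $Y$ that meet $B$, call two adjacent if they share a facet that meets $B$. A \emph{sheet over $B$} is a connected component of the resulting graph.

The oriented sum of the simplices in a sheet has its boundary outside $B$. So the signed number of them containing a generic point of $B$ does not depend on the point. This is the \emph{degree} of the sheet, and the sheet is \emph{essential} if its degree is non-zero.\end{definition}

The degrees of the sheets over $B$ sum to $\pm1$, so an essential sheet exists. Every essential sheet covers $B$. By additivity of degrees, it also contains an essential sheet over any ball $B'\subset B$.

\section{The thin part is shallow}\label{thin}

We recall the structure of $\HH^n-\Theta$; see \cite[Ch.~D]{BP}. Each component is either a \emph{tube} about the axis of a loxodromic or a \emph{cusp region} at a parabolic fixed point. Consider the rays that leave the axis orthogonally, or the geodesics that leave the fixed point. Along these, the displacement of each non-trivial element of the stabilizer strictly increases without bound. We can therefore \emph{push} the component, less its axis, continuously along them onto its boundary. Since $n\geq 3$, a generic path misses all the axes, so $\Theta$ is connected.

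The first lemma says that the larger the thick part is, the fewer times $f$ can cover it.

\begin{lemma}\label{few sheets} There are $D\geq\epsilon$ and an integer $k\geq1$, with $kD=O(t)$, such that for every $z\in\Theta$ the following hold. Each thick point is within $D$ of $\Gamma z$, and there are at most $k$ essential sheets over $B(z,D)$.\end{lemma}

\begin{proof} Take a maximal $\epsilon$-separated subset of $\Theta/\Gamma$, with $m$ points. By connectedness, any two points of $\Theta/\Gamma$ are within $2\epsilon m$ of each other in $M$. Put $D=2\epsilon m+\epsilon$.

The $\epsilon/2$-balls about the $m$ points are embedded and disjoint, and the $f(\sigma_i)$ have total volume $O(t)$. So some generic point of these balls has $k=O(t/m)$ preimages. It has a lift in $B(z,D)$, and each essential sheet over that ball has a simplex containing the lift.\end{proof}

\begin{lemma}\label{cusps} One can choose, equivariantly, a horoball $H$ in each cusp region so that $d(H,\Theta)>\delta$, the region lies within $O(t)$ of $H$, and the flat manifold $\partial H/\Gamma_H$ has diameter $2^{O(t)}$. Here $\Gamma_H$ is the stabilizer of $H$.\end{lemma}

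\begin{proof} The boundary of the region is a graph over a horosphere, so its image in $\HH^n/\Gamma_H$ is connected. This image consists of thick points, and by our choice of $\epsilon$ its $\epsilon$-neighborhood embeds in $M$. Packing $\epsilon/2$-balls as above shows that it has diameter $O(\vol(M))=O(t)$ in $\HH^n/\Gamma_H$. Put $\partial H$ at distance $\delta+1$ above the highest point of the graph. Then any two points of $\partial H/\Gamma_H$ are at hyperbolic distance $O(t)$, hence at Euclidean distance $2^{O(t)}$.\end{proof}

We call these the \emph{chosen horoballs}, and let $\Omega$ be the complement of their interiors. It is a deformation retract of $\HH^n$, and $\Omega/\Gamma$ is compact. The translations have bounded index in $\Gamma_H$, so the lemma has the following consequence.

\begin{fact}\label{lattice} If $\Gamma'<\Gamma$ has index $O(t)$, then the translations in $\Gamma'\cap\Gamma_H$ form a lattice of covering radius $2^{O(t)}$ on $\partial H$.\end{fact}

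\begin{lemma}\label{tubes} Each tube lies within $O(t)$ of its axis.\end{lemma}

For $n\geq4$ this is essentially the estimate of \cite{Rez}. For closed $3$-manifolds it follows from the diameter bound of \cite{White}, whose strategy of combining the coarea formula with linear algebra we borrow. We give a proof that allows cusps.

\begin{proof} Suppose first that $n\geq4$. Let $g$ generate the stabilizer of the tube, with translation length $\ell<\epsilon$. Its rotational part has $m=\lfloor (n-1)/2\rfloor$ angles. Put $q=\lceil\ell^{-1/(m+1)}\rceil$. By Dirichlet's approximation theorem, there is a positive $j\leq q^m$ such that all the angles of $g^j$ are $O(1/q)$. Its translation length is also $O(1/q)$, so the tube contains all points within $\log q-O(1)$ of the axis.

If $q$ is large, it follows that $\vol(M)$ is at least a constant times $\ell q^{n-1}\geq q^{n-2-m}\geq q$. Thus $q=O(t)$. A point at distance $s$ from the axis has $\sinh\frac12d(y,g^iy)\geq\cosh s\,\sinh(\ell/2)$ for all $i\neq0$, so the tube lies within $O(\log t)$ of the axis.

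Now let $n=3$. The tube is round, and we may assume that its radius $r$ is at least $2$. Map the $2$-skeleton $X^{(2)}$ to $M$ by a map $h$ that induces $\rho$, takes the vertices outside the image of the closed tube, and is geodesic and non-degenerate on triangles. Its area is $O(t)$. By the coarea formula, there is a generic $s\in(r-1,r)$ with the following property. If $N\subset M$ is the solid torus of radius $s$ about the core and $T=\partial N$, then the graph $Z=h^{-1}(T)$ has length $O(t)$. Put $W=h^{-1}(N)$.

The flat torus $T$ has area $O(t)$, and its systole is bounded below. So $H^1(T;\ZZ)$ has a basis $\alpha,\beta$ represented by parallel forms of bounded norm. Let $\lambda=p\alpha+q\beta$ be the restriction of a generator of $H^1(N;\ZZ)$. It is primitive and Poincar\'e dual to the meridian, so its norm is $2\pi\sinh s/\mathrm{area}(T)$. It therefore suffices to show that $|p|,|q|\leq 2^{O(t)}$.

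\begin{claim} For $\xi\in H^1(T;\RR)$, the class $h^*\xi\in H^1(Z;\RR)$ extends over $W$ if and only if $\xi$ is a multiple of $\lambda$.\end{claim}

Multiples of $\lambda$ clearly extend. Suppose some other $\xi$ does. Fix a lift $\widetilde N\subset\HH^3$ of $N$. The pullback of $\xi$ to $\partial\widetilde N$ extends over the exterior of $\widetilde N$ as a non-zero multiple $\mu$ of linking number with the axis. By the Mayer--Vietoris sequence, $\tilde h^*\mu$ extends over all of $\widetilde X^{(2)}$. This complex is simply connected, so $\tilde h^*\mu=0$. We will contradict this by finding a loop in $\widetilde X^{(2)}$ whose image misses $\widetilde N$ and links it.

By cocompactness there is a constant $\kappa$, whose value is irrelevant, such that each loop in $\Omega$ is homotopic to the image of a loop in $\widetilde X^{(2)}$ by a homotopy moving no point farther than $\kappa$. The chosen horoballs within $\kappa$ of $\widetilde N$ fall into finitely many orbits under its stabilizer. Take a plane orthogonal to the axis whose ideal boundary misses their centers. It meets finitely many of them, each in a compact set, so a large circle in it misses them all. Push this circle out of the other chosen horoballs. The result is a linking loop in $\Omega$ that stays farther than $\kappa$ from $\widetilde N$. This proves the claim.

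We now express the claim by linear equations. Represent $\alpha$ and $\beta$ by linear maps $T\to\RR/\ZZ$. By averaging, each has a generic level set that crosses $h(Z)$ only $O(t)$ times. Counting crossings with sign gives integer cocycles on $Z$ of $\ell^1$-norm $O(t)$.

The set $W$ meets each triangle in finitely many disjoint convex disks. Each is bounded by arcs of $Z$ and by at most three intervals in edges of $X$. Take an unknown $y_I$ for each such interval $I$. Then $h^*(a\alpha+b\beta)$ extends over $W$ exactly when the equations
$$\textstyle\sum_I\pm y_I+\sum_{J}\big(a\,\alpha(J)+b\,\beta(J)\big)=0$$
have a solution. There is one equation for each disk, and the sums run over the intervals $I$ and arcs $J$ in its boundary.

At most one disk in each triangle meets all three sides, and only $O(t)$ disks have an arc on which $\alpha$ or $\beta$ is non-zero. Every other non-trivial equation reads $y_I=0$ or $y_I=\pm y_{I'}$. Use these to eliminate unknowns. What remains is an integer system whose coefficients have absolute values summing to $O(t)$. Its minors are bounded by products of the $\ell^1$-norms of its rows, hence by $2^{O(t)}$. By Cramer's rule it has an integer solution with $(a,b)\neq(0,0)$ and $|a|,|b|\leq2^{O(t)}$. By the claim, $(a,b)$ is a multiple of the primitive vector $(p,q)$.\end{proof}

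\begin{corollary}\label{paths} For $z\in\Theta$, every point of $\Omega$ is within $O(t)$ of $\Gamma z$. Any two points $y,y'$ of $\Theta$ are joined by a path in $\Theta\cap B(y,2d(y,y')+O(t))$, and the same holds with $\Omega$ in place of $\Theta$.\end{corollary}

\begin{proof} By Lemmas \ref{cusps} and \ref{tubes}, every point of $\Omega$ is within $O(t)$ of $\Theta$, so Lemma \ref{few sheets} gives the first assertion. For the second, perturb the segment $[y,y']$ off the axes and push it into $\Theta$ or $\Omega$. It enters no chosen horoball to a depth greater than $d(y,y')$, so no point moves farther than $d(y,y')+O(t)$.\end{proof}

\section{Finding short elements}\label{finding}

Given a simplex $\sigma_i$, a sample point $x$ on it, and a radius $R$, we define finite subsets of $\Gamma$, using $x$ as the base point. Let $\mathcal{C}$ be the sheet over $B(x,R)$ that contains $\sigma_i$. Put
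$$S_0=\{\gamma\gamma'^{-1}\,:\,\gamma\sigma_l,\ \gamma'\sigma_l\in\mathcal{C}\mbox{ for some }l\}\cap\Gamma[R],\qquad S_{j+1}=S_jS_j\cap\Gamma[R].$$
These sets are symmetric, contain the identity, and increase with $j$.

\begin{proposition}\label{short} There is $r_0=O(t)$ such that the following holds for every constant $C$. For any large enough $R=O(t)$, there are a simplex $\sigma_i$, a sample point $x$ on it within $\delta$ of $\Theta$, an integer $j=O(t)$, and a subgroup $\Gamma'<\Gamma$ of index at most $k$, such that
$$\Gamma=\Gamma'\,\Gamma[r_0]\qquad\mbox{and}\qquad S_j\cap\Gamma[Ct]=\Gamma'[Ct].$$
The constants in the bounds for $R$ and $j$ depend on $C$, but that for $r_0$ does not.\end{proposition}

\begin{proof} Take $k$ and $D$ from Lemma \ref{few sheets}, and put $r_0=k(3D+2\delta)$. We may assume that $Ct\geq r_0$.

Choose $z\in\Theta$ and an essential sheet over $B(z,r_0+2\delta+D)$. One of its simplices contains $z$. After translating by $\Gamma$, we may assume that this simplex is some $\sigma_i$. Let $x$ be a sample point on it with $d(x,z)\leq\delta$. For large $R$, the sheet $\mathcal{C}$ contains our essential sheet. Note also that $x\in\Omega$, and that $\Gamma[r]$ has $2^{O(r+1)}$ elements.

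\begin{claim}\label{pigeon} Among any $k+1$ elements of $\Gamma[r_0]$ there are two, $\gamma$ and $\gamma'$, with $\gamma\gamma'^{-1}\in S_0$.\end{claim}

For $\gamma\in\Gamma[r_0]$, the ball $B(\gamma z,D)$ lies in $B(z,r_0+2\delta+D)$. So $\mathcal{C}$ contains an essential sheet over it. That sheet is $\gamma\mathcal{E}$ for one of the at most $k$ essential sheets $\mathcal{E}$ over $B(z,D)$. Two of the given elements share the same $\mathcal{E}$. If $\eta\sigma_l\in\mathcal{E}$, then $\gamma\eta\sigma_l$ and $\gamma'\eta\sigma_l$ both lie in $\mathcal{C}$. This proves the claim, since we may take $R\geq2r_0$.

Let $A=\{a\in\Gamma\,:\,d(z,az)\leq3D\}$. Start with $F=\{1\}$. As long as some $\phi\in F$ and $a\in A$ have $\phi a\notin S_0F$, adjoin $\phi a$ to $F$. The $l$th element adjoined is a product of at most $l$ members of $A$, so it lies in $\Gamma[r_0]$ if $l\leq k$. By Claim \ref{pigeon} the process stops, with
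\begin{equation}\label{closed} \#F\leq k,\qquad F\subset\Gamma[r_0],\qquad FA\subset S_0F.\end{equation}
Fix a radius $r=O(t)$ with $r\geq r_0$. How large it must be will be specified at the end of the proof, independently of $R$.

\begin{claim}\label{reach} For large enough $R=O(t)$ there is $j_0=O(t)$ with $\Gamma[r]\subset S_{j_0}F$.\end{claim}

For $\gamma\in\Gamma[r]$, join $z$ to $\gamma z$ by a path in $\Theta$ as in Corollary \ref{paths}. Follow this path by points of $\Gamma z$ within $D$ of it. We obtain a sequence $1=\gamma_0,\hdots,\gamma_m=\gamma$ in $\Gamma[2r+O(t)]$ with each $\gamma_{l-1}^{-1}\gamma_l\in A$. After repetitions are removed, $m=2^{O(t)}$.

By (\ref{closed}) and induction, $\gamma_l=s_1\cdots s_l\phi_l$ with $s_l\in S_0$ and $\phi_l\in F$. Each $s_1\cdots s_l=\gamma_l\phi_l^{-1}$ moves $x$ a distance $O(t)$, and hence so does each product of consecutive $s_l$. Take $R$ larger than this distance and larger than $2r$. Multiplying along a balanced binary tree now shows that $s_1\cdots s_m\in S_{\lceil\log_2(m+1)\rceil}$. This proves the claim.

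\begin{claim}\label{equivalence} For some $j=O(t)$, the relation $\gamma\gamma'^{-1}\in S_j$ is an equivalence relation on $\Gamma[r]$, and each of its classes meets $F$.\end{claim}

Call $I\subset F$ \emph{$l$-independent} if $\phi\phi'^{-1}\notin S_l$ for all distinct $\phi,\phi'\in I$. The largest size of an $l$-independent set lies between $1$ and $k$, and it does not increase with $l$. So it is the same for $l$ and $l+4$, for some $l$ with $j_0\leq l\leq j_0+4k$. Let $I$ be an $(l+4)$-independent set of this size. It is a maximal $l$-independent set, so $F\subset S_lI$. By Claim \ref{reach}, each $\gamma\in\Gamma[r]$ then has a label $c(\gamma)\in I$ with $\gamma c(\gamma)^{-1}\in S_{l+1}$.

Every product formed in this argument is a quotient of two members of $\Gamma[r]$, and so lies in $\Gamma[R]$. If $c(\gamma)=c(\gamma')$, then $\gamma\gamma'^{-1}\in S_{l+2}$. Conversely, if $\gamma\gamma'^{-1}\in S_{l+2}$, then
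$$c(\gamma)c(\gamma')^{-1}=\big(c(\gamma)\gamma^{-1}\big)\big(\gamma\gamma'^{-1}\big)\big(\gamma'c(\gamma')^{-1}\big)\in S_{l+4},$$
so $c(\gamma)=c(\gamma')$. The claim holds with $j=l+2$.

It remains to recognize the classes as cosets. By Corollary \ref{paths} there is a path-connected, relatively open set $U\subset\Omega$ of diameter $O(t)$, with $x\in U$ and $\Gamma U=\Omega$. Let $E=\{\eta\in\Gamma\,:\,\eta U\cap U\neq\emptyset\}$. Since $\Omega$ is simply connected, a theorem of Macbeath \cite{Mac} says that $\Gamma$ is presented by the generators $E$ and the relations $\eta\eta'=\eta''$ that hold among them.

Choose $r$ so large that $FEE\subset\Gamma[r]$. Also require that each $\gamma\in\Gamma[Ct]$ be a product of members of $E$ whose initial subproducts all lie in $\Gamma[r]$. This is possible with $r=O(t)$: cover the path in $\Omega$ from $x$ to $\gamma x$ given by Corollary \ref{paths} with translates of $U$.

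Write $[\gamma]$ for the class of $\gamma\in\Gamma[r]$. For $\phi\in F$ and $\eta\in E$, define $[\phi]\cdot\eta=[\phi\eta]$. The quotient $\gamma\gamma'^{-1}$ is unchanged when both elements are multiplied on the right by $\eta$. So this operation is well defined, and $[\gamma]\cdot\eta=[\gamma\eta]$ whenever $\gamma$ and $\gamma\eta$ both lie in $\Gamma[r]$. It therefore respects the relations, and defines a right action of $\Gamma$ on a set with at most $k$ elements.

Let $\Gamma'$ be the stabilizer of $[1]$. For $\gamma\in\Gamma[Ct]$ we have $[1]\cdot\gamma=[\gamma]$, so $\gamma\in\Gamma'$ if and only if $\gamma\in S_j$. Every class is $[1]\cdot\phi$ for some $\phi\in F$, so $\Gamma=\Gamma'F$.\end{proof}

\section{The Voronoi cell}\label{voronoi}

Here we turn Proposition \ref{short} into an algorithm. In the next two lemmas, $\Gamma$ still comes from a geometric candidate, and $\Gamma'$ and $x$ are as in that proposition. Their implied constants do not depend on $C$. Since $\Gamma=\Gamma'\Gamma[r_0]$, Corollary \ref{paths} shows that every point of $\Omega$ is within $O(t)$ of $\Gamma'x$.

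\begin{lemma}\label{edges} Let $\cals\subset\HH^n$ be $\Gamma'$-invariant. Suppose that $\Omega$ lies within $O(t)$ of $\cals$, and that $\cals$ lies within $O(t)$ of $\Omega$. If two points of $\cals$ lie on the boundary of a metric ball whose interior misses $\cals$, then they are at distance $O(t)$.\end{lemma}

\begin{proof} Let $b=O(t)$ bound both distances in the hypothesis. We may assume that the ball has radius greater than $b$. Let $y$ be its center, and let $s\in\cals$ lie on its boundary. A point of $[s,y]$ farther than $b$ from $s$ is farther than $b$ from all of $\cals$. So these points all lie in one chosen horoball $H$, the one containing $y$.

Use upper half-space coordinates in which $\partial H$ has height $1$. Then $s$ has height between $e^{-b}$ and $e^b$. No translation in $\Gamma'\cap\Gamma_H$ brings $s$ closer to $y$, so by Fact \ref{lattice} their horizontal distance is $2^{O(t)}$. Any two such points $s$ are therefore at hyperbolic distance $O(t)$.\end{proof}

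Applied to $\cals=\Gamma'x$, the lemma shows that for large $C$ the set $\Gamma'[Ct]$ contains the side pairings of the Voronoi cell of $x$. It thus passes the Poincar\'e test.

To pass from $\Gamma'$ to $\Gamma$ we must shorten the given generators modulo $\Gamma'$. Walking from one orbit point to the next could take too long, since a geodesic may travel far around a cusp. We cross each cusp in a single step instead.

\begin{lemma}\label{reduce} There is $r_1=O(t)$ such that the following holds for large enough $C$. Given the list $\Gamma'[Ct]$ and an element $\gamma\in\Gamma$, all of size $2^{O(t)}$, one can find in time $2^{O(t)}$ an element $w\in\Gamma'$ with $|w^{-1}\gamma|\leq r_1$. It is a product of at most $|\gamma|$ matrices, each of size $2^{O(t)}(1+|\gamma|)$.\end{lemma}

\begin{proof} We make a list of \emph{moves}. It contains $\Gamma'[Ct]$, and one more element for each point at infinity fixed by $n-1$ independent translations in $\Gamma'[Ct]$. To define this element, put the point at $\infty$, and choose independent translations that realize the successive minima of their lattice. Express the horizontal displacement from $x$ to $\gamma x$ in terms of them, and round the coefficients to integers. The move is the resulting translation.

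The integers are $2^{O(1+|\gamma|)}$, since translations move $x$ a distance bounded below. The entries of the move are quadratic polynomials in these integers, so it has the stated size.

We claim that if $|\gamma|>r_1$, then some move $w$ has $|w^{-1}\gamma|\leq|\gamma|-1$. Repeatedly applying the best move then proves the lemma. Let $b=O(t)$, $b\geq1$, be such that $\Omega$ lies within $b$ of $\Gamma'x$. Take $r_1>2b$, and consider the part of $[x,\gamma x]$ at distance between $2b$ and $r_1$ from $x$. If it contains a point of $\Omega$, take $w\in\Gamma'$ with $wx$ within $b$ of this point. Then $w$ is a move provided $Ct\geq r_1+b$, and $|w^{-1}\gamma|\leq|\gamma|-b$.

Otherwise this part lies in one chosen horoball $H$. Put $\partial H$ at height $1$, so that $x$ has height between $e^{-2b}$ and $1$. By Fact \ref{lattice}, for large $C$ the center of $H$ contributes a move $w$, and the horizontal distance from $wx$ to $\gamma x$ is $2^{O(t)}$. Since $\gamma x\in\Omega$, the segment leaves $H$ at a point $y$. From there on it descends, so $y$ has horizontal distance at most $1$ from $\gamma x$. Thus $d(wx,y)=O(t)$, with a bound independent of $r_1$. Choose $r_1$ to exceed this bound by $1$. As $d(x,y)\geq r_1$, we obtain
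$$d(wx,\gamma x)\leq r_1-1+d(y,\gamma x)\leq|\gamma|-1.$$
This proves the claim.\end{proof}

If $x$ is within $\delta$ of $\Theta$, then $\Gamma[1]$ has a bounded number of elements. Considering powers of an element, we find a constant $c_0>0$ such that $\Gamma[c_0]=\{1\}$ for all such $x$.

We now stop assuming that we know which candidate is geometric.

\begin{proposition}\label{list} In time $2^{O(t)}$ one can find a geometric candidate, with image $\Gamma$, and a point $x$ with $\Gamma[c_0]=\{1\}$. For any $r=O(t)$, one can then list $\Gamma[r]$ in time $2^{O(t)}$.\end{proposition}

\begin{proof} Fix $C$ large enough for the two lemmas above, and then fix $R$ and the bound on $j$ from Proposition \ref{short}. For each candidate $\rho$, each $\sigma_i$, each sample point $x$ on it, and each $j$ up to this bound, carry out the following steps. Write $\Gamma=\rho(\Pi)$. Abandon the run if a test fails, or if it exceeds a time limit of the form $2^{O(t)}$.
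\begin{enumerate}
\item Compute the sheet $\mathcal{C}$ by breadth-first search from $\sigma_i$, and then compute $S_0,\hdots,S_j$. Store each matrix once, along with a word in $\Pi$ that produced it.
\item Apply the Poincar\'e test to $S_j\cap\Gamma[Ct]$. Let $\Lambda$ be the resulting lattice.
\item Substitute the stored words of the side pairings into the relations of $\Lambda$. Test by Lemma \ref{candidate} that the results are trivial in $\Pi$.
\item List $\Lambda[Ct]$, and start with $\Phi=\{1\}$. For each $\phi\in\Phi$, and each $\gamma$ that is a generator of $\Gamma$ or the inverse of one, use the procedure of Lemma \ref{reduce} to find a member of $\Lambda\phi\gamma\cap\Gamma[r_1]$. Adjoin it to $\Phi$, and continue until nothing new appears.
\item List $\Lambda[c_0+r_1]\,\Phi$, and test that no non-trivial member of it lies in $\Gamma[c_0]$.
\end{enumerate}

We first show that any run that finishes is correct. Step (3) gives a homomorphism $\iota\colon\Lambda\to\Pi$ with $\rho\iota=\mathit{id}$. In particular, $\Lambda$ is torsion-free. Composing $\iota$ with the holonomy of $M$ and applying Fact \ref{rigidity}(1), we see that $\iota(\Lambda)$ has finite index in $\Pi$. Since $\rho$ is discrete and faithful on this subgroup and $\Pi$ is torsion-free, the candidate is geometric.

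After step (4), the set $\Lambda\Phi$ is closed under right multiplication by the generators and their inverses, so it equals $\Gamma$. Therefore $\Gamma[r]\subset\Lambda[r+r_1]\,\Phi$ for every $r$, and step (5) shows that $\Gamma[c_0]=\{1\}$. By packing, $\Lambda[r+r_1]$ then has $2^{O(t)}$ elements when $r=O(t)$. We list it by the search described below Fact \ref{poincare}, and so obtain $\Gamma[r]$.

We next show that the run supplied by Lemma \ref{candidate} and Proposition \ref{short} finishes. By Lemma \ref{samples}, $\mathcal{C}$ has $2^{O(t)}$ simplices, so the words stored for $S_0$ have length $2^{O(t)}$. Their length at most doubles in each of the $O(t)$ rounds that follow, and each $S_l$ has $2^{O(t)}$ elements.

The test in step (2) is passed with $\Lambda=\Gamma'$, by Lemma \ref{edges}. The test in step (3) is passed because $\rho$ is faithful. In step (4), $\Phi\subset\Gamma[r_1]$ has $2^{O(t)}$ elements, and $|\phi\gamma|\leq r_1+2^{O(t)}$ throughout. So every matrix that occurs is a product of $2^{O(t)}$ generators and moves, each of size $2^{O(t)}$. The test in step (5) is passed by our choice of $c_0$.

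This run thus takes time $2^{O(t)}$, and we set the time limit accordingly. There are $2^{O(t)}$ runs in all.\end{proof}

\section{Tessellating and comparing manifolds}\label{hull}

Take $\Gamma$ and $x$ from Proposition \ref{list}. Since $\Gamma[c_0]=\{1\}$, Fact \ref{lattice} shows that $x$ lies no deeper than $O(t)$ in any chosen horoball. So by Corollary \ref{paths}, $\Omega$ lies within $O(t)$ of $\Gamma x$. The point $x$ depends on the input triangulation, and our first task is to replace its orbit with a set that does not.

\begin{definition} A pair $g,h\in\Gamma$ is \emph{non-elementary} if $g$ and $h$ have no common fixed point at infinity. For such a pair let
$$Q_{g,h}(y)=\cosh d(y,gy)+\cosh d(y,hy).$$
Let $\mu$ be the infimum of $Q_{g,h}(y)$ over all non-elementary pairs and all $y\in\HH^n$. The \emph{canonical set} $\cals$ consists of the points $y$ such that $Q_{g,h}(y)=\mu$ for some non-elementary pair.\end{definition}

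\begin{lemma}\label{canonical} The set $\cals$ is a non-empty union of finitely many $\Gamma$-orbits, and it lies within $O(t)$ of $\Gamma x$. For $r=O(t)$, one can list $\cals\cap B(x,r)$ in time $2^{O(t)}$.\end{lemma}

\begin{proof} The function $Q_{g,h}$ is convex. It is proper, since a ray along which it stayed bounded would end at a common fixed point. Being also real-analytic, it is constant on no segment, so it has a unique minimum point $y_{g,h}$.

The group $\Gamma$ is generated by elements that move a given thick point at most $3D=O(t)$. In a torsion-free discrete group, non-trivial elements that share a fixed point at infinity have the same fixed set. So two of these generators form a non-elementary pair, and $\mu\leq2^{O(t)}$.

Suppose that $Q_{g,h}(y)\leq\mu+1$. Then $y$ lies no deeper than $O(t)$ in any chosen horoball, for otherwise both $g$ and $h$ would preserve that horoball. After conjugating we thus have $d(x,y)=O(t)$ and $g,h\in\Gamma[O(t)]$. Only finitely many pairs are therefore relevant, which proves the first assertion and lets us compute $\mu$.

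Likewise, each point of $\cals\cap B(x,r)$ is $y_{g,h}$ for some $g,h\in\Gamma[2r+O(t)]$, and Proposition \ref{list} lists these elements. We record the point by the pair $(g,h)$. Comparing two minimum values, or testing a fixed first-order condition on boundedly many such points, is then a fixed first-order condition on boundedly many matrices.\end{proof}

A \emph{flag} of the Delaunay tessellation of $\cals$ is a chain $P_0\subset\cdots\subset P_n$ of cells with $\dim P_i=i$. For each $i$, exactly one other flag differs from a given one only in $P_i$. Joining these two by an edge of color $i$ gives a connected graph, on whose nodes $\Gamma$ acts freely. Let $\mathcal{G}(M)$ be the quotient.

\begin{lemma}\label{flags} The colored graph $\mathcal{G}(M)$ can be computed in time $2^{O(t)}$.\end{lemma}

\begin{proof} By Fact \ref{deblois}, near a point $s\in\cals$ the set $\Hull(\cals)$ agrees with a polyhedral cone, whose extreme rays run along the edges at $s$. Each such edge projects to a compact cell with an empty metric circumsphere. By Lemmas \ref{canonical} and \ref{edges}, its other endpoint lies in $B(s,r)$ for a fixed $r=O(t)$. The cone is therefore spanned by the $2^{O(t)}$ vectors $s'-s$, for $s'\in\cals\cap B(s,r)$. Its faces correspond to the cells containing $s$, the horospherical ones included.

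Choose orbit representatives for $\cals$ within $O(t)$ of $x$, using the list $\Gamma[O(t)]$ to test equivalence. At each representative $s$, compute the faces of the cone, and from these its flags. This gives each node of $\mathcal{G}(M)$ exactly once, along with the edges of colors $1,\hdots,n$.

Record a flag by points $s=s_0,s_1,\hdots,s_n$ of $\cals\cap B(s,r)$ such that $s_0,\hdots,s_i$ affinely span its $i$th face. Its neighbor of color $0$ is recorded by $s_1,s_0,s_2,\hdots,s_n$. Apply the element of $\Gamma[O(t)]$ that takes $s_1$ to a representative, and compare affine spans to find the resulting flag in our list.\end{proof}

\begin{theorem}\label{main}\Main\end{theorem}

\begin{proof} Compute $\mathcal{G}(M)$. From each node, number the nodes by a breadth-first search that takes the colors in order, and write down the resulting adjacency table. Let $s(M)$ be the lexicographically least of these tables. This takes time polynomial in the number of nodes, and $s(M)$ is a complete isomorphism invariant of the colored graph.

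Choose, equivariantly, a point in the relative interior of each compact cell. For each horospherical cell choose its parabolic fixed point. Every cell is the cone on its boundary from the chosen point, so the simplices spanned by the flags tile $\HH^n$. Now take one $n$-simplex for each node of $\mathcal{G}(M)$, with vertices labeled $0,\hdots,n$. For each edge of color $i$, glue the two facets opposite the vertices labeled $i$. The result is the end compactification of $M$, and this proves (1).

The link of an added point is a closed flat manifold of dimension at least two, so $M$ is exactly the set of manifold points of this complex. Hence $s(M)$ determines $M$ up to homeomorphism. Conversely, suppose two inputs have homeomorphic interiors. By Fact \ref{rigidity}(1), an isometry of $\HH^n$ conjugates one lattice to the other. It takes one canonical set to the other, and since it is linear it also takes one convex hull to the other. The colored graphs are thus isomorphic, and this proves (2).\end{proof}

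\begin{corollary}\label{knots}\Knots\end{corollary}

\begin{proof} From each diagram one constructs, in polynomial time, a triangulation of the knot exterior with $O(c)$ tetrahedra \cite{HLP}. By the theorem of Gordon--Luecke \cite{GL}, the knots are equivalent if and only if their complements are homeomorphic. Apply Theorem \ref{main}.\end{proof}

We end with the decomposition used in \cite{Weeks}. Horospherical cusp neighborhoods determine a $\Gamma$-invariant set $\calv$ of light-like vectors. By \cite{EP}, the $n$-dimensional faces of $\Hull(\calv)$ are finite-sided, have space-like support planes, and project to a tessellation of $\HH^n$ by ideal polyhedra. It is unchanged when all the vectors are rescaled by one factor.

\begin{proposition}\label{EP} Suppose that $M$ is as in Theorem \ref{main} and is not compact. The polyhedra and face pairings of its Epstein--Penner decomposition, for cusp neighborhoods of equal volume, can be computed in time $2^{O(t)}$.\end{proposition}

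\begin{proof} By Lemma \ref{cusps}, the flat manifolds $\partial H/\Gamma_H$ have volumes between $2^{-O(t)}$ and $2^{O(t)}$. So shrinking each chosen horoball by a distance $O(t)$ equalizes the volumes. Let $\calv$ correspond to the shrunken horoballs, and let $\calv_r$ consist of the vectors whose horoballs meet $B(x,r)$.

We can list $\calv_r$ for $r=O(t)$. Indeed, by Fact \ref{lattice}, for each of these horoballs the list $\Gamma[O(t)]$ contains a basis of the translation lattice of its stabilizer, and a representative of each coset of that lattice. These determine its center and the volumes of its cross-sections. Its vector is then a vector over $K$, multiplied by a root of bounded order of an element of $K$.

The support plane of an $n$-dimensional face has a normal $y\in\HH^n$, and the vertices of the face correspond to the horoballs nearest $y$. There are several of these and they are disjoint, so $y$ lies in none of them. Hence $y$ is within $O(t)$ of $\Gamma x$, and within $O(t)$ of each of these horoballs.

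For large $r=O(t)$, every face thus has a translate with $y\in B(x,r/3)$. For such $y$, the nearest horoballs all belong to $\calv_r$. So these faces are exactly the facets of $\Hull(\calv_r)$ whose support planes separate it from the origin and have a normal in $B(x,r/3)$. We find them by brute force.

Finally, the normals of adjacent faces are within $O(t)$ of the same two disjoint horoballs, hence within $O(t)$ of each other. All the identifications can therefore be found in $\Gamma[O(t)]$.\end{proof}

\begin{thebibliography}{99}

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BP} R.~Benedetti and C.~Petronio, \emph{Lectures on hyperbolic geometry}, Springer, 1992.

\bibitem{CL} A.~Coward and M.~Lackenby, An upper bound on Reidemeister moves, \emph{Amer. J. Math.} 136 (2014).

\bibitem{DG} F.~Dahmani and D.~Groves, The isomorphism problem for toral relatively hyperbolic groups, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 107 (2008).

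\bibitem{DeB} J.~DeBlois, The Delaunay tessellation in hyperbolic space, \emph{Math. Proc. Cambridge Philos. Soc.} 164 (2018).

\bibitem{EP} D.~B.~A.~Epstein and R.~C.~Penner, Euclidean decompositions of noncompact hyperbolic manifolds, \emph{J. Differential Geom.} 27 (1988).

\bibitem{EPe} D.~B.~A.~Epstein and C.~Petronio, An exposition of Poincar\'e's polyhedron theorem, \emph{Enseign. Math.} 40 (1994).

\bibitem{Gar} H.~Garland, A rigidity theorem for discrete subgroups, \emph{Trans. Amer. Math. Soc.} 129 (1967).

\bibitem{GR} H.~Garland and M.~S.~Raghunathan, Fundamental domains for lattices in ($\RR$-)rank 1 semisimple Lie groups, \emph{Ann. of Math.} 92 (1970).

\bibitem{GL} C.~McA.~Gordon and J.~Luecke, Knots are determined by their complements, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{HLP} J.~Hass, J.~C.~Lagarias and N.~Pippenger, The computational complexity of knot and link problems, \emph{J. ACM} 46 (1999).

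\bibitem{HW} C.~D.~Hodgson and J.~R.~Weeks, Symmetries, isometries and length spectra of closed hyperbolic three-manifolds, \emph{Experiment. Math.} 3 (1994).

\bibitem{Kup} G.~Kuperberg, Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization, \emph{Pacific J. Math.} 301 (2019).

\bibitem{Lac} M.~Lackenby, A polynomial upper bound on Reidemeister moves for each link type, arXiv preprint, 2024.

\bibitem{Mac} A.~M.~Macbeath, Groups of homeomorphisms of a simply connected space, \emph{Ann. of Math.} 79 (1964).

\bibitem{Man} J.~Manning, Algorithmic detection and description of hyperbolic structures on closed 3-manifolds with solvable word problem, \emph{Geom. Topol.} 6 (2002).

\bibitem{Mos} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Princeton University Press, 1973.

\bibitem{Pra1} G.~Prasad, Strong rigidity of $\mathbb{Q}$-rank 1 lattices, \emph{Invent. Math.} 21 (1973).

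\bibitem{Pra2} G.~Prasad, Discrete subgroups isomorphic to lattices in semisimple Lie groups, \emph{Amer. J. Math.} 98 (1976).

\bibitem{Rez} A.~Reznikov, The volume and the injectivity radius of a hyperbolic manifold, \emph{Topology} 34 (1995).

\bibitem{Riley} R.~Riley, Applications of a computer implementation of Poincar\'e's theorem on fundamental polyhedra, \emph{Math. Comp.} 40 (1983).

\bibitem{Scull} J.~Scull, The homeomorphism problem for hyperbolic manifolds I, arXiv preprint, 2021.

\bibitem{Sela} Z.~Sela, The isomorphism problem for hyperbolic groups I, \emph{Ann. of Math.} 141 (1995).

\bibitem{Weeks} J.~R.~Weeks, Convex hulls and isometries of cusped hyperbolic 3-manifolds, \emph{Topology Appl.} 52 (1993).

\bibitem{Weil} A.~Weil, On discrete subgroups of Lie groups II, \emph{Ann. of Math.} 75 (1962).

\bibitem{White} M.~E.~White, A diameter bound for closed hyperbolic 3-manifolds, arXiv preprint, 2001.

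\end{thebibliography}

\end{document}
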